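# Inverse Problems for Coupled Waves with Several Velocities

Claude

*Autonomous unpublished manuscript*

**Abstract:** *We consider a self-adjoint system of wave equations on a bundle $V=V_1\oplus\dots\oplus V_N$ over a manifold of dimension $n\ge2$. Each channel $V_a$ has its own Riemannian metric $g_a$, and the channels interact through lower order terms. We show that waves generated and observed in an arbitrarily small open set determine the manifold, the bundle, all the metrics and the lower order terms, up to one diffeomorphism and a unitary gauge transformation. Nothing is assumed about geodesics. The hypotheses are pointwise: the interaction does not vanish to infinite order, and the velocities are distinct, with one further inequality when $N\ge4$. For $N=2$ the velocities may cross, provided $g_1-g_2$ vanishes on no tangent hyperplane. For every pair of constant metrics violating this condition, uniqueness fails.*

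## 1. Introduction

Inverse problems for waves with a single velocity are well understood. The boundary control method of Belishev [1] and Belishev and Kurylev [5], combined with Tataru's unique continuation theorem [22], recovers an arbitrary Riemannian manifold, whatever its caustics and trapped rays. The method extends to systems in which all components travel at the same speed. Examples are Maxwell's equations with a polarization independent velocity [15], Dirac-type operators [14] and connection Laplacians [16].

Many media, however, carry several kinds of waves, which move at different speeds and are converted into each other. Extending the theory to such systems is a long-standing problem, see [3, 4, 6]. The obstacle is that unique continuation advances at the slowest speed, while supports grow at the fastest. The waves produced in a given time therefore cannot be identified with the functions supported in a domain of influence. On an interval the obstacle is real: the response of a two-velocity system does not determine its coefficients, see [3, 4].

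In higher dimensions, Belishev [2] treated a Lamé-type system that decouples completely. Methods based on propagation of singularities recover elastic wave speeds under simplicity or convex foliation conditions [7, 20, 21]. For recent work on leakage and collision relations in multi-velocity systems, see Yi [23]. Elliptic methods need no conditions on rays. They cover matrix Schrödinger operators [11] and, recently, isotropic elasticity [9] and one arbitrary metric [19], but in each of these problems all the metrics belong to one conformal class. We know of no earlier uniqueness theorem, free of conditions on rays, for coupled wave equations with unrelated smooth metrics.

**1.1. Formulation of the problem.** We study the system
$$(\partial_t^2+L)u=f,\qquad u|_{t=0}=\partial_tu|_{t=0}=0,\tag{1.1}$$
where $L$ is self-adjoint and has the form
$$L=\operatorname{diag}(-\Delta_{g_1},\dots,-\Delta_{g_N})+\text{a full matrix of first order operators}.$$
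The source $f$ is supported in an open set $\omega$, and $u$ is observed in $\omega$. The problem is to determine the manifold, the bundle and $L$.

Our starting point is the boundary control method, as used by Kurylev and Lassas [14]. From inner products of waves they build a unitary copy of a Dirac operator, and they read the index from this copy before any geometry is known. They then localize by means of the chirality, which allows a wave to be reflected in time. We too use inner products, of waves whose evenness in time resembles that reflection. For two systems with equal data this gives a unitary operator $U$ with $UL=\tilde LU$.

The new step is to study the support of the kernel of $U$ near the edge of the region where the two systems are already identified. Let $\delta$ be the distance by which this support departs from the diagonal, and let $m$ be the size of the difference of the metrics. Unique continuation, used in both variables of the kernel, gives $\delta\le m$. A Taylor expansion of $U$ gives $m\le C\delta^\lambda$ with $\lambda>1$. Hence $\delta=0$, and the identified region grows.

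Some of the tools are borrowed. Unique continuation is phrased through normals to the support, as in [12, §§8.5–8.6]. Test functions in doubled variables come from the theory of viscosity solutions [8]. The extension of a maximal local identification follows the scheme of [17]. As we understand it, moments of a local transfer of solutions also play a role in [19]; no result of that paper is used.

Section 2 contains the definitions and results. Section 3 concerns unique continuation. In Section 4 we construct $U$, and in Section 5 we bound its support. The uniqueness theorems are proved in Section 6, and the counterexamples are given in Section 7. Section 8 treats boundary measurements and Dirac-type systems. The Appendix recalls why Tataru's theorem holds for our systems.

## 2. Definitions and main results

**2.1. Definitions.** Let $M$ be a connected smooth manifold of dimension $n\ge2$, possibly with boundary. Let $g_1,\dots,g_N$ be smooth Riemannian metrics on $M$, with $(M,g_1)$ complete as a metric space. Put $p_a(x,\xi)=|\xi|_{g_a}$ for $\xi\in T_x^*M$. Let $V=V_1\oplus\dots\oplus V_N$ be an orthogonal sum of non-zero Hermitian bundles, called *channels*. The space $L^2(M,V)$ is defined with the volume of $g_1$.

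**Definition 2.1.** A *multi-velocity system* is a second order differential operator $L$ on $V$ with smooth coefficients and principal symbol $\bigoplus_ap_a^2\,I_{V_a}$, realized as a self-adjoint operator that is bounded below. Its domain is required to contain $C_0^\infty(M^{\rm int},V)$ and to consist of sections in $H^2_{\rm loc}(M,V)$ that vanish on $\partial M$.

For compact $M$ this is the Dirichlet realization. We denote the blocks of $L$ by $L_{ab}$.

**Example 1.** Anisotropic membranes joined by springs obey
$$\rho_a\partial_t^2u_a-\operatorname{div}(\sigma_a\nabla u_a)+\sum_bq_{ab}u_b=0,\qquad q_{ab}=q_{ba}.$$
Here $g_a^{-1}=\sigma_a/\rho_a$, and the blocks $L_{ab}$ with $a\ne b$ have order zero.

**Example 2.** On a closed manifold let $D=\bigoplus_aD_a+Q$, where $D_a$ is a self-adjoint Dirac-type operator for $g_a$ and $Q$ is a Hermitian endomorphism. Then $D^2$ is a multi-velocity system.

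Objects belonging to a second system carry a tilde.

**Definition 2.2.** An *equivalence* between open sets $O\subset M$ and $\tilde O\subset\tilde M$ consists of a diffeomorphism $\Phi:O\to\tilde O$ and a unitary bundle isomorphism $A$ over $\Phi$ such that $AV_a=\tilde V_a$ for all $a$, and $\tilde LA=AL$.

Comparison of principal symbols shows that then $\Phi^*\tilde g_a=g_a$ for every $a$.

**2.2. Velocities and coupling.** We say that **(V)** holds at $x$ if one of the following is true at $x$.

**(V1)** $N=2$, and $g_1-g_2$ does not vanish identically on any hyperplane of $T_xM$.

**(V2)** $p_1(\xi)<\dots<p_N(\xi)$ for $\xi\ne0$, and
$$\frac{p_{a'}(\xi)}{p_a(\xi)}>\frac{p_{b'}(\eta)}{p_b(\eta)}\qquad\text{whenever } a<b<b'<a',\quad \xi,\eta\ne0.\tag{2.1}$$

For $N\le3$, condition (2.1) is empty, so (V2) only says that the velocities are distinct. For any $N$, it holds for distinct conformal metrics and for all metrics near them. For $n\ge3$, (V1) allows the two characteristic cones to cross.

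A real quadratic form vanishes on a hyperplane exactly when it has at most one positive and at most one negative eigenvalue. Diagonalizing $g_a$ and $g_b$ simultaneously, we see that (V) implies
$$p_a^2-p_b^2\ \text{ vanishes on no hyperplane of }T^*_xM,\qquad a\ne b.\tag{2.2}$$

Let $r\in\{0,1\}$. A system has *coupling of order $r$* if all $L_{ab}$ with $a\ne b$ have order at most $r$. Every system has coupling of order 1. Join $a$ and $b$ by an edge if the symbol of order $r$ of $L_{ab}$ does not vanish to infinite order at $x$. We say that **(C$_r$)** holds at $x$ if the resulting graph on $\{1,\dots,N\}$ is connected.

**2.3. Data for the inverse problem.** Let $\omega\subset M^{\rm int}$ be open and non-empty, and let $u^f$ solve (1.1). The response operator is
$$\Lambda f=u^f|_{(0,T)\times\omega},\qquad f\in C_0^\infty((0,T)\times\omega,V).$$
For each system we assume that either $T=\infty$, or $T>2\sup_x\operatorname{dist}_g(x,\omega)$ for some metric $g$ with $g\ge g_a$ for all $a$. Here distances are measured along curves in $M^{\rm int}$.

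Two systems *have the same data* if there are a diffeomorphism $\kappa:\omega\to\tilde\omega$ and a unitary bundle isomorphism $K$ over $\kappa$ with $KV_a=\tilde V_a$ and $\tilde\Lambda K=K\Lambda$. In that case $(\kappa,K)$ is an equivalence. Indeed, $\Lambda(\partial_t^2+L)w=w$ for $w\in C_0^\infty((0,T)\times\omega,V)$, and it suffices to apply $(\partial_t^2+\tilde L)K$ to this identity.

**2.4. Main results.**

**Theorem 2.3.** *Let $L$ and $\tilde L$ be multi-velocity systems with coupling of order $r$ and with the same data. Assume that $L$ satisfies (V) and (C$_r$) at every point of $M^{\rm int}\setminus\omega$. Then $(\kappa,K)$ extends to an equivalence between $M^{\rm int}$ and $\tilde M^{\rm int}$.*

When $r=1$, the second system is arbitrary. If the metrics are known, no condition on the coupling is needed.

**Theorem 2.4.** *Let $L$ and $\tilde L$ be multi-velocity systems on the same manifold, with the same metrics, and let (V) hold on $M^{\rm int}\setminus\omega$. If they have the same data with $\kappa=\mathrm{id}$, then $K$ extends to an equivalence over the identity of $M^{\rm int}$.*

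For two constant metrics, (V1) is also necessary.

**Theorem 2.5.** *Let $g_1,g_2$ be constant metrics on $\mathbb R^n$ whose difference vanishes on a hyperplane. There are a half-space $\omega$ and an infinite-dimensional family of systems on $\mathbb R^n\times\mathbb C^2$ with these metrics, all satisfying (C$_1$) and having the same response operator for $T=\infty$. No two of them are related by an equivalence extending the identity of $\omega$.*

**Remark 2.6.** Some condition on the coupling is needed in Theorem 2.3. If $L$ splits into two groups of channels over a ball outside $\omega$, one group can be moved by a diffeomorphism supported in that ball without changing the data. We do not settle the intermediate case of couplings that vanish to infinite order. Nor do we treat crossing velocities for $N\ge3$, or decide whether (2.1) is necessary for $N\ge4$.

## 3. Wave equation and unique continuation

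**3.1. Basic properties.** Put $\mathcal W(t)=\cos(t\sqrt L)$. By elliptic regularity, the elements of $\mathcal D(L^\infty)=\bigcap_k\mathcal D(L^k)$ are smooth on $M$ and vanish on $\partial M$. For such an element $\eta$, the wave $\mathcal W(t)\eta$ is smooth in $(t,x)$. Below, a *solution* means a smooth solution of $(\partial_t^2+L)u=0$ on $\mathbb R\times M^{\rm int}$.

We use finite speed of propagation in its local form, which follows from the usual energy estimate. Suppose that $p_a\le c|\xi|$ for all $a$ in a coordinate ball $\{|x-z|<\varrho\}$. Then a solution with zero Cauchy data on this ball vanishes for $|x-z|+c|t|<\varrho$.

**3.2. Unique continuation.** The next result is Tataru's theorem [22, 13]. Its extension to systems with diagonal principal part is due to Eller, Isakov, Nakamura and Tataru [10]; see the Appendix.

**Theorem 3.1.** *Let $u$ be a solution and $\varphi$ a smooth real function. If $\varphi|_{\operatorname{supp}u}$ has a local maximum at $(t_0,x_0)$, then at this point $|\partial_t\varphi|=p_a(x_0,d_x\varphi)$ for some $a$.*

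It is essential for us that this includes surfaces which are timelike for some channels and spacelike for the others.

**Lemma 3.2.** *Let $g\ge g_a$ for all $a$, and let $O$ be open. A solution that vanishes on $(-\tau,\tau)\times O$ vanishes where $|t|+\operatorname{dist}_g(x,O)<\tau$.*

*Proof:* After multiplying $g$ by a constant arbitrarily close to 1, we may assume that $p_a(\xi)>|\xi|_g$ for $\xi\neq0$. Suppose that $u$ vanishes near $(t_0-\varrho,t_0+\varrho)\times\{z\}$, where the closed ball of radius $\varrho$ lies in a normal neighborhood of $z$.

If $\operatorname{supp}u$ met the double cone $|t-t_0|+\operatorname{dist}_g(x,z)<\varrho$, then for small $\varepsilon$ the function
$$\varphi=-\operatorname{dist}_g(x,z)-\sqrt{(t-t_0)^2+\varepsilon^2}$$
would have a local maximum on $\operatorname{supp}u$ in that cone, at a point with $x\ne z$. There $|\partial_t\varphi|<1<p_a(d_x\varphi)$ for all $a$, contrary to Theorem 3.1. So $u$ vanishes in the cone. The lemma follows by varying $t_0$ and $\varrho$ and moving $z$ in short steps along curves starting in $O$. $\square$

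## 4. Inner products and controllability

In Sections 4–6 the two systems have the same data.

**4.1. The intertwining operator.**

**Proposition 4.1.** *There is a unitary operator $U:L^2(M,V)\to L^2(\tilde M,\tilde V)$ such that $UL=\tilde LU$ and $U\phi=K\phi$ for $\phi\in C_0^\infty(\omega,V)$.*

*Proof:* By Duhamel's formula, $\Lambda$ determines $\langle\mathcal W(t)\phi,\psi\rangle$ for $|t|<T$ and $\phi,\psi\in C_0^\infty(\omega,V)$. For even waves the Blagovestchenskii identity is
$$2\mathcal W(t)\mathcal W(s)=\mathcal W(t+s)+\mathcal W(t-s).\tag{4.1}$$
Let $X_\tau$ be the span of the $\mathcal W(t)\phi$ with $|t|<\tau$. By (4.1), the rule $U\mathcal W(t)\phi=\tilde{\mathcal W}(t)K\phi$ defines an isometry of $X_{T/2}$ onto $\tilde X_{T/2}$.

The space $X_\tau$ is dense if $\tau=\infty$ or $\tau>\sup_x\operatorname{dist}_g(x,\omega)$. Indeed, if $\eta\perp X_\tau$, then $\mathcal W(t)\eta=0$ on $(-\tau,\tau)\times\omega$. Mollifying in $t$ and applying Lemma 3.2 gives $\eta=0$. The same holds for $\tilde X_\tau$, so $U$ extends to a unitary operator.

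By (4.1), for small $|s|$ we have $U\mathcal W(s)=\tilde{\mathcal W}(s)U$ on a dense space $X_\tau$, hence everywhere. Finally, $L\eta=\lim_{s\to0}2s^{-2}(\eta-\mathcal W(s)\eta)$, and the limit exists exactly for $\eta\in\mathcal D(L)$. Thus $UL=\tilde LU$. $\square$

In particular, $U$ maps $\mathcal D(L^\infty)$ onto $\mathcal D(\tilde L^\infty)$.

**4.2. Normals to the support.** Let $F\subset M^{\rm int}\times\tilde M^{\rm int}$ be the support of the Schwartz kernel of $U$.

**Proposition 4.2.** *If $\varphi(x,y)$ is smooth and $\varphi|_F$ has a local maximum at $(x_0,y_0)$, then for some $a$ and $b$*
$$p_a(x_0,d_x\varphi)=\tilde p_b(y_0,d_y\varphi).$$

*Proof:* Let $Z\subset\mathbb R\times M^{\rm int}\times\tilde M^{\rm int}$ be the support of the kernel of $U\mathcal W(t)=\tilde{\mathcal W}(t)U$. Continuity in $t$ and finite speed of propagation give $Z\cap\{t=0\}=\{0\}\times F$.

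We first show that each slice $Z^{y}=\{(t,x):(t,x,y)\in Z\}$ has the property stated for $\operatorname{supp}u$ in Theorem 3.1. Let $\psi|_{Z^y}$ have a local maximum at $z$. Subtracting $|\cdot-z|^2$, we make the maximum strict in a closed ball $B$ about $z$.

Since $(z,y)\in Z$, there are test sections $v_k$, supported within distance $1/k$ of $y$, such that the support of the solution $u_k=\mathcal W(t)U^*v_k$ comes within $1/k$ of $z$. Also
$$\operatorname{supp}u_k\subset\bigcup\{Z^{y'}:y'\in\operatorname{supp}v_k\}.$$
Let $z_k$ maximize $\psi$ on $B\cap\operatorname{supp}u_k$. Every limit point of $(z_k)$ lies in $B\cap Z^y$ and has $\psi\ge\psi(z)$. Hence $z_k\to z$. We apply Theorem 3.1 at $z_k$ and let $k\to\infty$. In the same way, the slices with fixed $x$ have the corresponding property for $\tilde L$.

Now make the maximum of $\varphi|_F$ strict, and maximize $\varphi(x,y)-kt^2$ over the part of $Z$ in a small compact neighborhood of $(0,x_0,y_0)$. The maximizers $(t_k,x_k,y_k)$ tend to $(0,x_0,y_0)$. For large $k$, the two slices through such a point give
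$$p_a(x_k,d_x\varphi)=2k|t_k|=\tilde p_b(y_k,d_y\varphi).$$
It remains to pass to a subsequence along which $a$ and $b$ are fixed. $\square$

## 5. The support near the edge of the known region

**5.1. Coordinates.** Let $\Omega$ be the set of points of $M^{\rm int}$ having a neighborhood $O$ such that $U$ acts on $C_0^\infty(O,V)$ as an equivalence onto an open subset of $\tilde M^{\rm int}$. This set is open and contains $\omega$.

The local equivalences are determined by $U$, so they combine into one pair $(\Phi,A)$ on $\Omega$. The map $\Phi$ is injective because $U$ is. Testing against sections $Av$ and using unitarity, we obtain
$$(Uu)|_{\Phi(\Omega)}=A(u|_\Omega)\qquad\text{for all }u\in L^2(M,V).\tag{5.1}$$

Let $\Omega_0\subset\Omega$ be a ball with closure inside a chart of $M^{\rm int}$. Let $o\in\partial\Omega_0$ be a point where (V) holds. Our aim is to show that $o\in\Omega$. Choose coordinates $x=(x',x_n)$ centered at $o$ in which
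$$\Omega_0=\{x_n<|x'|^2\}\quad\text{near }o.$$
The map $\Phi$ preserves $g_1$-lengths and $(\tilde M,\tilde g_1)$ is complete. So $\Phi(x)$ has a limit $\tilde o$ as $x\to o$ in $\Omega_0$.

Take smooth sections $e_i$ with compact support in the chart which form a frame near $o$. We choose each of them in a single channel, with $e_1$ in $V_1$. If $e_i$ lies in $V_a$, let $\tilde e_i$ be the $\tilde V_a$-component of $Ue_i$. These sections are smooth and vanish on $\partial\tilde M$. By (5.1) and continuity, their Gram matrix at $\tilde o$ equals that of the $e_i$ at $o$. Hence $\tilde o\in\tilde M^{\rm int}$, and the $\tilde e_i$ form a frame near $\tilde o$. Put
$$y^j=\operatorname{Re}\big(\text{coefficient of }\tilde e_1\text{ in }U(x^je_1)\big).\tag{5.2}$$
Then $y^j\circ\Phi=x^j$ on $\Omega_0$ near $o$. Since $\Phi$ is an isometry, the $dy^j$ have the same Gram matrix at $\tilde o$ as the $dx^j$ at $o$. So $y$ is a coordinate system centered at $\tilde o$.

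In these coordinates and frames, $L$ and $\tilde L$ are matrix operators near $0\in\mathbb R^n$, and
$$\tilde L=L,\qquad Uu=u,\qquad U^*v=v\qquad\text{on }\Omega_0\text{ near }0,\tag{5.3}$$
for all $u,v\in L^2$. Until Subsection 6.2, any coordinates $y$ with property (5.3) would do.

**5.2. A first bound.** Let $d(x)=\max(x_n-|x'|^2,0)$.

**Lemma 5.1.** *If $(x,y)\in F$ and one of $x,y$ is close enough to the origin, then both lie in the charts and*
$$|x-y|\le C_0\min(d(x),d(y)).$$

*Proof:* Let $x$ be near the origin, and let $\varrho>d(x)$ be small. Choose $z\in\Omega_0$ with $|x-z|<\varrho$. Fix a large constant $C_1$, and then a much larger constant $C_2$.

Let $v\in C_0^\infty(\tilde M^{\rm int},\tilde V)$ vanish on $\{|y-z|<C_2\varrho\}$. By finite speed, $\tilde{\mathcal W}(t)v$ vanishes near $z$ for $|t|\le C_1\varrho$. By (5.3), so does $\mathcal W(t)U^*v$. Lemma 3.2 shows that $U^*v=0$ in the ball of radius $\varrho$ about $z$.

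Hence $(x,y)\in F$ implies $|y-z|\le C_2\varrho$. Letting $\varrho\to d(x)$ gives $|x-y|\le(C_2+1)d(x)$. The bound by $d(y)$ follows by symmetry. $\square$

For small $s>0$ define the compact sets
$$\Pi_s=\{|y'|^2\le y_n\le s\},\qquad F_s=\{(x,y)\in F:y\in\Pi_s\},$$
and the numbers
$$\delta(s)=\max_{F_s}|x-y|,\qquad m(s)=\max_a\max_{\Pi_s}|\tilde g_a^{-1}-g_a^{-1}|.$$
Both functions are non-decreasing and right-continuous, and they tend to zero with $s$.

Let $\nu=(0,\dots,0,1)$. We use Proposition 4.2 in the following form.

**Lemma 5.2.** *Let $\xi\in\mathbb R^n$ and $\theta\in C^\infty(\mathbb R)$. Suppose that $\xi\cdot(x-y)-\theta(y_n)$ attains its maximum over $F_s$ at a point with $x\ne y$ and $y_n<s$. Then at that point, for some $a$ and $b$,*
$$p_a(x,\xi)=\tilde p_b(y,\xi+\theta'(y_n)\nu).$$

*Proof:* Nearby points of $F$ also have $x\ne y$. By Lemma 5.1 they have $d(y)>0$, so they belong to $F_s$. The maximum is therefore a local maximum on $F$, and Proposition 4.2 applies. $\square$

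**5.3. The tangent cone.** The following lemma is where $n\ge2$ and (V) are essential. We write $p_a(\xi)=p_a(0,\xi)$.

**Lemma 5.3.** *Let $G\subset\{z\in\mathbb R^n:z_n>0\}$ be compact with $\nu\in G$, and let $H(\xi)=\max_{z\in G}\xi\cdot z$. Assume that for every $\xi$ there are $a,b$ with*
$$p_a(\xi)=p_b(\xi',H(\xi)).\tag{5.4}$$
*Then $G=\{\nu\}$.*

*Proof:* We must show that $H(\xi)=\xi_n$. Say that $\xi$ has *type* $(a,b)$ if (5.4) holds. Completing the square, write
$$p_a(\xi',t)^2=q_a(\xi')+c_a^2(t-t_a)^2,\tag{5.5}$$
where $c_a>0$ and $t_a=t_a(\xi')$ is linear. The form $q_a$ is dual to the restriction of $g_a$ to $\{x_n=0\}$.

For fixed $\xi'$, the function $f(t)=H(\xi',t)$ is convex and satisfies $f(t)\ge t$. Its difference quotients are at least $\gamma=\min_Gz_n>0$. Type $(a,a)$ means that $f(t)=t$ or $f(t)=2t_a-t$.

*Case (V1).* The forms $q_1$ and $q_2$ differ. By continuity it suffices to treat $\xi'$ with $q_1(\xi')\ne q_2(\xi')$. Number the channels so that $\mu=q_1(\xi')-q_2(\xi')>0$.

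We claim that $f(t_1)=t_1$. Otherwise $f(t)>t>t_1$ on $(t_1,t_1+\varepsilon)$ for small $\varepsilon$. Each of the four types defines a closed set, so one type holds on a whole subinterval. Each possibility is contradictory:

- Type $(a,a)$ gives $f=2t_a-t$, which is decreasing.
- Type $(1,2)$ gives $c_2^2(f-t_2)^2=\mu+c_1^2(t-t_1)^2$. Then $|f'|\le c_1^2\varepsilon/(c_2\sqrt\mu)$, which is less than $\gamma$ for small $\varepsilon$.
- Type $(2,1)$ gives $c_1(f-t_1)=\sqrt{c_2^2(t-t_2)^2-\mu}$, which is strictly concave.

This proves the claim, and the same argument applies to $-\xi'$. So the sublinear function $H(\xi)-\xi_n$ vanishes at $\pm(\xi',t_1)$. It is therefore invariant under translations along that vector. It follows that $f$ is affine on each of the half-lines $t>t_1$ and $t<t_1$.

On either half-line some type occurs infinitely often. Hence $p_a(\xi',t)^2=p_b(\xi',\ell(t))^2$ for all real $t$, where $\ell$ is the increasing affine function equal to $f$ on that half-line. Taking minima over $t$ gives $q_a(\xi')=q_b(\xi')$. Thus $a=b$, and then $\ell(t)=t$.

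*Case (V2).* Consider three closed subsets of the unit sphere. Let $\Sigma_0$ be the set where $H(\xi)=\xi_n$. Let $\Sigma_+$ be the set where some type with $a<b$ occurs, and $\Sigma_-$ the set where some type with $a>b$ occurs. As the velocities are distinct, $\Sigma_0$ meets neither of the other two.

Suppose that $\xi$ has types $(a,b)$ and $(a',b')$ with $a<b$ and $a'>b'$, and put $\eta=(\xi',H(\xi))$. The ordering of the velocities forces $a'-a$ and $b'-b$ to have the same sign. So $a<b<b'<a'$ or $b'<a'<a<b$. In both cases, dividing one of the two identities (5.4) by the other contradicts (2.1). The three sets are thus disjoint.

At any remaining point, $f(t)=2t_a-t$ for some $a$. Since $f$ increases, this happens at most $N$ times on each line $\xi'=\text{const}$. So the union of the three closed sets is dense, and hence is the whole sphere. The sphere is connected, so it equals one of them.

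Now $H(\nu)\ge1$ gives $\nu\notin\Sigma_+$, and $-1\le H(-\nu)<0$ gives $-\nu\notin\Sigma_-$. Therefore the sphere is $\Sigma_0$. $\square$

**Lemma 5.4.** *We have $\delta(s)=o(s)$ as $s\to0$.*

*Proof:* Let $G$ consist of $\nu$ and of all limits of $\nu+(x-y)/y_n$ along sequences in $F$ with $y\to0$ and $y_n>0$. By Lemma 5.1, $G$ is compact and $z_n\ge(1+C_0)^{-1}$ on $G$. We have to show that $G=\{\nu\}$, so it suffices to verify (5.4).

Fix $\xi$ and put $h=H(\xi)-\xi_n\ge0$. If $h=0$ there is nothing to prove. Otherwise there are points of $F$ with $y\to0$, $y_n=s_k$ and $\xi\cdot(x-y)=(h+o(1))s_k$. Also $\xi\cdot(x-y)\le(h+o(1))y_n$ uniformly on $F_{2s_k}$. Maximize
$$\xi\cdot(x-y)-hy_n-(y_n-s_k)^2/s_k$$
over $F_{2s_k}$. The maximum is $o(s_k)$. At a maximizer, therefore, $y_n=(1+o(1))s_k$ and $\xi\cdot(x-y)>0$. Lemma 5.2 applies with $\theta'(y_n)=h+o(1)$. Since $\tilde p_b=p_b$ at the origin, we obtain (5.4) in the limit. $\square$

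**5.4. A bound in terms of the metrics.**

**Proposition 5.5.** *For all small $s$, $\delta(s)\le m(s)$.*

*Proof:* Choose a basis of covectors $\xi$ such that $p_a(0,\xi)\ne p_b(0,\xi)$ for $a\ne b$, and $\partial_{\xi_n}p_a(0,\xi)\ne0$ for all $a$. By (2.2) these conditions hold on an open dense set. Let $\xi$ be a basis element or its negative, and put $e=\delta+m$.

There are $\sigma_0,C_1>0$ such that, for small $t$, $(x,y)\in F_t$ and $0\le\sigma\le\sigma_0$,
$$p_a(x,\xi)=\tilde p_b(y,\xi+\sigma\nu)\quad\Longrightarrow\quad\sigma\le C_1e(t).\tag{5.6}$$
Indeed, the first condition on $\xi$ forces $a=b$. The second then gives
$$c\sigma\le|p_a(y,\xi+\sigma\nu)-p_a(y,\xi)|\le C(m(t)+|x-y|).$$

By Lemma 5.4, for small $s$ we have $|\xi|\delta(3s)<\sigma_0s$ and $C_1e(3s)<\sigma_0$. Let $0<\varepsilon<s$ and $C_1e(s+\varepsilon)<\sigma<\sigma_0$. Choose a smooth $\theta$ with $\sigma\le\theta'\le\sigma_0$, such that $\theta(t)=\sigma t$ for $t\le s$ and $\theta'(t)=\sigma_0$ for $t\ge s+\varepsilon$.

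Suppose that $\xi\cdot(x-y)-\theta(y_n)$ has a positive maximum on $F_{3s}$. At a maximizer $x\ne y$, and $y_n<3s$ because $\theta(3s)\ge\sigma_0s$. Lemma 5.2 and (5.6) give $\theta'(y_n)\le C_1e(y_n)$. If $y_n\le s+\varepsilon$, this contradicts the choice of $\sigma$. If $y_n>s+\varepsilon$, it contradicts $C_1e(3s)<\sigma_0$.

Hence $\xi\cdot(x-y)\le\sigma s$ on $F_s$. Let $\sigma$ decrease to $C_1e(s+\varepsilon)$, and then let $\varepsilon\to0$. Using all the chosen $\xi$, we get $\delta(s)\le Cs(\delta(s)+m(s))$. This proves the claim when $Cs\le\frac12$. $\square$

## 6. Taylor expansion of $U$. Proof of Theorems 2.3 and 2.4

**6.1. The first order part.** For a smooth vector function $u$ on the chart, let $Uu$ stand for $U(\chi u)$, where $\chi$ is a fixed cut-off function equal to 1 near the origin. By Lemma 5.1, near the origin $Uu$ does not depend on $\chi$, and $\tilde LUu=ULu$ there. Applying $U$ to matrices column by column, put
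$$\mathcal T=A_0+B^j\partial_j,\qquad A_0=U(I),\qquad B^j=U(x^jI)-y^jA_0.$$
Repeated coordinate indices are summed. The operator $\mathcal T$ has smooth coefficients, agrees with $U$ on affine functions, and is the identity on $\Omega_0$. By the choice of the $\tilde e_i$, the diagonal blocks of $A_0$ are identity matrices.

**Lemma 6.1.** *For small $s$ and every smooth $u$,*
$$\|B^j\|_{L^2(\Pi_s)}\le C\delta(s),\qquad\|(U-\mathcal T)u\|_{L^2(\Pi_s)}\le C_u\delta(s)^2.$$

*Proof:* Take a small $\delta>\delta(s)$ and tile $\mathbb R^n$ by cubes of side $\delta$. Let $Q$ be a cube that meets $\Pi_s$, with center $z$, and let $Q^*$ be the concentric cube of side $3\delta$. If a test section $v$ is supported in $Q\cap\Pi_s$, then $U^*v$ is supported in $Q^*$. By duality,
$$\|Uw\|_{L^2(Q\cap\Pi_s)}\le C\|w\|_{L^2(Q^*)}.$$
Since $B^j=U((x^j-z^j)I)-(y^j-z^j)A_0$, we get $\|B^j\|_{L^2(Q\cap\Pi_s)}\le C\delta|Q|^{1/2}$.

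Next let $w$ be $u$ minus its first Taylor polynomial at $z$. Then $(U-\mathcal T)u=(U-\mathcal T)w$, while $w=O(\delta^2)$ and $\nabla w=O(\delta)$ on $Q^*$. Thus
$$\|(U-\mathcal T)u\|_{L^2(Q\cap\Pi_s)}\le C_u\delta^2|Q|^{1/2}.$$
Sum the squares over the cubes and let $\delta\to\delta(s)$. $\square$

**Corollary 6.2.** *If $\delta(s)=0$ for some $s>0$, then $o\in\Omega$, and $\Phi$ is the identity near $o$ in the chosen coordinates.*

*Proof:* By Lemma 6.1 and (5.3), $Uu=A_0u$ in a fixed neighborhood of the origin. So $\tilde LA_0=A_0L$ there. The principal symbols give $(\tilde p_a^2-p_b^2)(A_0)_{ab}=0$. By (2.2), $A_0=I$ near the origin, and hence $\tilde L=L$ there.

If $u$ is supported close to the origin, then so is $Uu$, by Lemma 5.1. Therefore $Uu=u$ for such $u$. As $U$ is unitary and the volume forms agree, the Hermitian structures agree too. $\square$

**6.2. A superlinear estimate.** For $j>0$, let $\mathcal I_j$ be the set of smooth functions $w$ near the origin that vanish on $\Omega_0$ and satisfy
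$$\max_{\Pi_s}|w|\le C_{j'}\,\delta(s)^{j'}\qquad\text{for every } 0<j'<j\text{ and all small }s.$$

A smooth function $w$ vanishing on $\Omega_0$ extends by zero from $\Pi_s$ to a smooth function on the half-space $\{y_n\le s\}$. All its Sobolev norms there are bounded uniformly for small $s$. The Sobolev embedding and interpolation inequalities on this half-space have constants independent of $s$. They give
$$\|w\|_{C^k(\Pi_s)}\le C_{w,k,\varepsilon}\|w\|_{L^2(\Pi_s)}^{1-\varepsilon},\qquad 0<\varepsilon<1.$$
So the $L^2$ norm may be used in the definition of $\mathcal I_j$, and $\mathcal I_j$ is closed under differentiation. It is also closed under multiplication by smooth functions, and $\mathcal I_j\mathcal I_k\subset\mathcal I_{j+k}$.

A matrix, polynomial or differential operator belongs to $\mathcal I_j$ if all its coefficients do. We write $\equiv$ for equality modulo $\mathcal I_2$.

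**Lemma 6.3.** *Let $w\in\mathcal I_1$ and $\beta w\in\mathcal I_2$, where the smooth function $\beta$ does not vanish to infinite order at the origin. Then $w\in\mathcal I_\lambda$ for some $\lambda>1$.*

*Proof:* Choose a constant vector field $\partial$ and an integer $k$ with $\partial^k\beta(0)\ne0$. Suppose that $(\partial^j\beta)w^{j+1}\in\mathcal I_{j+2}$, which is true for $j=0$. Then
$$(\partial^{j+1}\beta)w^{j+2}=w\,\partial\big((\partial^j\beta)w^{j+1}\big)-(j+1)(\partial^j\beta)w^{j+1}\partial w\in\mathcal I_{j+3}.$$
By induction $w^{k+1}\in\mathcal I_{k+2}$, and we take $\lambda=(k+2)/(k+1)$. $\square$

**Proposition 6.4.** *Let both systems have coupling of order $r$, and let $L$ satisfy (C$_r$) at $o$. In the coordinates (5.2), $m(s)\le C\delta(s)^\lambda$ for some $\lambda>1$ and all small $s$.*

*Proof:* *Step 1: linearization.* By Lemma 6.1, $B^j\in\mathcal I_1$, and for every smooth $u$
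$$(\tilde L\mathcal T-\mathcal TL)u=(U-\mathcal T)Lu-\tilde L(U-\mathcal T)u\in\mathcal I_2.$$
Taking for $u$ the monomials of degree at most three, we find that $\tilde L\mathcal T\equiv\mathcal TL$.

In particular $\tilde LA_0-A_0L\in\mathcal I_1$, so $(\tilde p_a^2-p_b^2)(A_0)_{ab}\in\mathcal I_1$. By (2.2), the block off-diagonal matrix $E=A_0-I$ lies in $\mathcal I_1$. Thus
$$X:=\mathcal T-I=B^j\partial_j+E\in\mathcal I_1,$$
and consequently $\tilde L-L\in\mathcal I_1$. Since $(\tilde L-L)X\in\mathcal I_2$, we obtain
$$\tilde L-L\equiv[X,L].\tag{6.1}$$

Write $L=-P^{jk}\partial_j\partial_k+S^j\partial_j+S^0$. For $\zeta\in\mathbb R^n$ put $P=P^{jk}\zeta_j\zeta_k$, $S=S^j\zeta_j$ and $B=B^j\zeta_j$.

The third order terms in (6.1) give $(p_a^2-p_b^2)B_{ab}\equiv0$. For $a\ne b$ we evaluate this on a basis of vectors $\zeta$ with $p_a(0,\zeta)\ne p_b(0,\zeta)$, and get $B_{ab}\equiv0$. With $B_a=B_{aa}$, the second order terms in (6.1) then read
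$$(p_a^2-\tilde p_a^2)I\equiv\{p_a^2,B_a\}+[B_a,S_{aa}],\tag{6.2}$$
$$0\equiv B_aS_{ab}-S_{ab}B_b+(p_a^2-p_b^2)E_{ab},\qquad a\ne b.\tag{6.3}$$
Here $\{f,h\}=\partial_\zeta f\cdot\partial_yh-\partial_yf\cdot\partial_\zeta h$.

*Step 2: each $B_a$ is a real vector field.* For a square matrix $R$ put $\pi R=R-(\operatorname{Re}R^1_1)I$, where $R^1_1$ is its first diagonal entry. Write $B_a=Y_aI+B_a'$, where $B_a'=\pi B_a$ and $Y_a=Y_a^j\zeta_j$ is real. The choice (5.2) means that
$$Y_1=0.\tag{6.4}$$
The left side of (6.2) is a real multiple of $I$. Applying $\pi$ therefore gives
$$\{p_a^2,B_a'\}+\pi[B_a',S_{aa}]\equiv0.$$
This is a linear ordinary differential equation for $B_a'$ along the Hamiltonian flow of $p_a^2$, with right-hand side in $\mathcal I_2$.

Take $\zeta$ from a fixed basis of vectors with $\partial_{\zeta_n}p_a^2(0,\zeta)<0$. The trajectory from $(y,\zeta)$, $y\in\Pi_s$, stays in $\{y_n\le s\}$. In time $O(s)$ it reaches $\{y_n=0\}$, where $B_a'=0$. Gronwall's inequality gives $B_a'\equiv0$.

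*Step 3: the vector fields agree.* Equation (6.3) has become
$$(Y_a-Y_b)S_{ab}+(p_a^2-p_b^2)E_{ab}\equiv0.$$
By (2.2) and compactness there is $c>0$ such that, for $y$ near the origin, every hyperplane contains a unit vector $\zeta$ with $|p_a^2-p_b^2|(y,\zeta)\ge c$. At each $y$ choose such a $\zeta$ in the kernel of the real linear form $Y_a-Y_b$. This shows that $E_{ab}\equiv0$.

Thus $X\equiv\bigoplus_aY_a^j\partial_j$. The off-diagonal blocks on the left of (6.1) have order at most $r$. So the terms of order $r+1$ give
$$(Y_a-Y_b)\,\sigma_r(L_{ab})\equiv0,$$
where $\sigma_r$ denotes the symbol of order $r$.

For polynomials of bounded degree, the norm of a product is comparable to the product of the norms. Hence each coefficient of $Y_a-Y_b$, multiplied by any coefficient of $\sigma_r(L_{ab})$, lies in $\mathcal I_2$. By Lemma 6.3 there is $\lambda_0\in(1,2]$ with $Y_a-Y_b\in\mathcal I_{\lambda_0}$ for every edge of the graph in (C$_r$).

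The graph is connected, so (6.4) gives $Y_a\in\mathcal I_{\lambda_0}$ for all $a$. By (6.2), $p_a^2-\tilde p_a^2\in\mathcal I_{\lambda_0}$. Any $\lambda\in(1,\lambda_0)$ will do. $\square$

**6.3. The global argument.** We first prove Theorem 2.3.

*Proof:* Suppose that $\Omega\ne M^{\rm int}$. Since $M^{\rm int}$ is connected, there is a coordinate ball $\Omega_0\subset\Omega$ with a boundary point $o\in M^{\rm int}\setminus\Omega$. By Propositions 5.5 and 6.4,
$$\delta(s)\le m(s)\le C\delta(s)^\lambda,\qquad\lambda>1,$$
for small $s$. As $\delta(s)\to0$, this forces $\delta(s)=0$ for small $s$. Corollary 6.2 gives $o\in\Omega$, a contradiction. Hence $\Omega=M^{\rm int}$.

It remains to show that $\Phi$ maps onto $\tilde M^{\rm int}$. Otherwise some smooth curve in $\tilde M^{\rm int}$, starting in $\tilde\omega$, leaves $\Phi(M^{\rm int})$ for the first time at a point $y$. The preimage of the part before $y$ has finite $g_1$-length, so it converges to a point $x\in M$.

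Take a test section $v$ with $v(y)\ne0$. By (5.1) and continuity, $|U^*v|(x)=|v|(y)\ne0$. Thus $x\notin\partial M$, and $\Phi(x)=y$. This is a contradiction. $\square$

Next we prove Theorem 2.4.

*Proof:* Replace $\Omega$ by the set of its points near which $\Phi=\mathrm{id}$. At a boundary point $o$ as above we have $\tilde o=o$, and we use the coordinates $y=x$ in place of (5.2). Then $m=0$. Proposition 5.5 gives $\delta(s)=0$ for small $s$, and Corollary 6.2 shows that $o$ belongs to the set. So the set is all of $M^{\rm int}$. $\square$

## 7. Degenerate metrics. Proof of Theorem 2.5

*Proof:* Choose linear coordinates in which $g_1=g_2$ on the hyperplane $x_n=0$. In (5.5) we then have $q_1=q_2=:q$. So
$$p_a^2=q(\xi')+\ell_a(\xi)^2,\qquad\ell_a(\xi)=c_a(\xi_n-t_a(\xi')).$$
For $\beta\in1+C_0^\infty(0,\infty)$ with $\beta>0$, put
$$D_\beta=\begin{pmatrix}\ell_1(-i\partial)&\beta(x_n)\\ \beta(x_n)&\ell_2(-i\partial)\end{pmatrix},\qquad L_\beta=D_\beta^2+q(-i\partial').$$
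With domain $H^2(\mathbb R^n)$, this is a non-negative multi-velocity system with metrics $g_1,g_2$. Its off-diagonal blocks have principal symbol $\beta(\ell_1+\ell_2)\ne0$, so (C$_1$) holds.

Let $\omega=\{x_n<0\}$, and take the Fourier transform in $x'$. For fixed $\xi'$, a solution of $\partial_tw+iD_\beta w=0$ on the half-line $x_n<0$ satisfies
$$\frac d{dt}\int_{-\infty}^0|w|^2dx_n=-\sum_ac_a|w_a(t,0)|^2\le0.$$
Apply this to the difference of the solutions for two choices of $\beta$ with the same initial value. It shows that $1_\omega e^{-itD_\beta}1_\omega$ is independent of $\beta$ for $t\ge0$. Taking adjoints gives the same for $t\le0$.

By the spectral theorem, $1_\omega h(D_\beta)1_\omega$ is independent of $\beta$ for every bounded Borel function $h$. This holds for each $\xi'$, so $1_\omega\cos(t\sqrt{L_\beta})1_\omega$ is independent of $\beta$. The response operators therefore coincide.

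An equivalence extending the identity of $\omega$ has $\Phi=\mathrm{id}$, because $\Phi$ is an isometry of $g_1$. Its bundle map is diagonal and unitary, so it preserves $|\beta(\ell_1+\ell_2)|$. Hence it preserves $\beta$. $\square$

## 8. Boundary measurements and Dirac-type systems

**8.1. Boundary measurements.** Let $M$ be compact, and let $\Gamma\subset\partial M$ be open and non-empty. Consider the smooth solutions of $(\partial_t^2+L)u=0$ on $\mathbb R_+\times M$ that vanish near $t=0$ and on $\mathbb R_+\times(\partial M\setminus\Gamma)$. Their values and first derivatives on $\mathbb R_+\times\Gamma$ form the *Cauchy data set*.

**Corollary 8.1.** *Let $L$ and $\tilde L$ be systems on compact manifolds with coupling of order $r$, and let $L$ satisfy (V) and (C$_r$) on $M$. Suppose that neighborhoods of $\Gamma$ and $\tilde\Gamma$, with their Hermitian bundles and channels, are identified so that the coefficients agree to infinite order on $\Gamma$. If the Cauchy data sets coincide, there is an equivalence between $M^{\rm int}$ and $\tilde M^{\rm int}$.*

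*Proof:* Push a small part of $\Gamma$ outwards, adding an open set $\omega$ to $M$. Extend $L$ to a multi-velocity system on the larger manifold. The same extension is smooth for $\tilde L$.

Let $f$ be a source in $\omega$. There is a solution on $\tilde M$ with the same Cauchy data on $\Gamma$ as $u^f|_M$. Gluing it to $u^f|_\omega$ gives an $H^2$ solution of the extended problem for $\tilde L$, which must be $\tilde u^f$. So the extended systems have the same data on $\omega$. Theorem 2.3 gives an equivalence that is the identity on $\omega$, and we restrict it to $M^{\rm int}$. $\square$

**8.2. Example 2, continued.** The next result extends the uniqueness theory for Dirac-type operators to several velocities.

**Corollary 8.2.** *Let $D$ and $\tilde D$ be as in Example 2. Assume that, at every $x\in M$, (V) holds and the pairs $a\neq b$ for which $Q_{ab}$ does not vanish to infinite order at $x$ form a connected graph on $\{1,\dots,N\}$. Suppose that a unitary channel-preserving map $(\kappa,K)$ intertwines the source-to-solution maps of $i\partial_t+D$ and $i\partial_t+\tilde D$ on $\mathbb R_+\times\omega$. Then it extends to an equivalence $(\Phi,A)$ with $\tilde DA=AD$.*

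*Proof:* The data determine $D|_\omega$ and $1_\omega e^{itD}1_\omega$ for $t\ge0$, hence for all $t$. So $D^2$ and $\tilde D^2$ have the same data.

Let $\gamma_a$ be the principal symbol of $D_a$. For $a\ne b$, the first order symbol of $(D^2)_{ab}$ is $R=\gamma_aQ_{ab}+Q_{ab}\gamma_b$, and
$$\gamma_aR-R\gamma_b=(p_a^2-p_b^2)Q_{ab}.$$
Therefore $D^2$ satisfies (C$_1$), and Theorem 2.3 provides $(\Phi,A)$.

The symmetric differential operator $\tilde D-ADA^{-1}$ commutes with $\tilde{\mathcal W}(t)$ and annihilates $C_0^\infty(\tilde\omega,\tilde V)$. It thus annihilates the dense space $\tilde X_\infty$, and so it is zero. $\square$

## Appendix. Unique continuation for systems

We recall how Theorem 3.1 follows from the scalar theory, as in [10]. In a frame adapted to the channels, the system reads
$$\Box_au_a=\sum_bR_{ab}(x,\partial_x)u_b,\qquad\Box_a=\partial_t^2-g_a^{jk}\partial_j\partial_k,$$
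where the $R_{ab}$ have order one. Let $z=(t,x)$ and $\varphi(z_0)=0$. Suppose that $\varphi\le0$ on $\operatorname{supp}u$ near $z_0$, and that $d\varphi(z_0)$ is non-characteristic for every $\Box_a$. We must show that $u=0$ near $z_0$.

Let $\psi$ be the second Taylor polynomial at $z_0$ of $\varphi+k\varphi^2-|z-z_0|^2$. For large $k$, it is strongly pseudoconvex in $\{\xi_t=0\}$ for all the $\Box_a$ at once. Put $\mathcal Q=e^{\varepsilon\partial_t^2/2\tau}e^{\tau\psi}$ and $\|w\|_\tau=\|\nabla w\|+\tau\|w\|$.

Tataru's Carleman estimate [22, 13], see also [18], states the following. For each sufficiently small $\varepsilon>0$ there are $c,C>0$ such that
$$\tau^{1/2}\|\mathcal Qw\|_\tau\le C\|\mathcal Q\Box_aw\|+Ce^{-c\tau}\|e^{\tau\psi}w\|_{H^2}$$
for large $\tau$ and all smooth $w$ supported near $z_0$.

The coefficients of $R_{ab}$ do not depend on $t$, so they commute with $\mathcal Q$. Hence $\|\mathcal QR_{ab}w\|$ is bounded by $C\|\mathcal Qw\|_\tau$ plus a remainder of the same kind. After summation over all components, the factor $\tau^{1/2}$ absorbs these terms.

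Apply the resulting estimate to $\chi u$, where $\chi$ has small support and equals 1 near $z_0$. On $\operatorname{supp}(\chi u)$ we have $\psi\le-|z-z_0|^2/2$. Therefore $\|\mathcal Q(\chi u)\|=O(e^{-c'\tau})$ for some $c'>0$. For a compactly supported function, such a bound implies vanishing on $\{\psi>-c'\}$, by [22, 13]. Thus $u=0$ near $z_0$.

## References

[1] M. Belishev, An approach to multidimensional inverse problems for the wave equation, *Dokl. Akad. Nauk SSSR* 297 (1987).

[2] M. Belishev, Dynamical inverse problem for a Lamé type system, *J. Inverse Ill-Posed Probl.* 14 (2006).

[3] M. Belishev, Recent progress in the boundary control method, *Inverse Problems* 23 (2007).

[4] M. Belishev, A. Blagovestchenskii, S. Ivanov, The two-velocity dynamical system: boundary control of waves and inverse problems, *Wave Motion* 25 (1997).

[5] M. Belishev, Y. Kurylev, To the reconstruction of a Riemannian manifold via its spectral data (BC-method), *Comm. PDE* 17 (1992).

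[6] M. Belishev, I. Lasiecka, The dynamical Lamé system: regularity of solutions, boundary controllability and boundary data continuation, *ESAIM Control Optim. Calc. Var.* 8 (2002).

[7] P. Caday, M. de Hoop, V. Katsnelson, G. Uhlmann, Recovery of discontinuous Lamé parameters from local dynamic boundary data, arXiv:1903.05553.

[8] M. Crandall, H. Ishii, P.-L. Lions, User's guide to viscosity solutions of second order partial differential equations, *Bull. Amer. Math. Soc.* 27 (1992).

[9] H. Diao, Y. Dong, U. Durdiev, W. Zhou, Fixed-frequency and finite-time uniqueness in three-dimensional isotropic elasticity, arXiv:2611.07642.

[10] M. Eller, V. Isakov, G. Nakamura, D. Tataru, Uniqueness and stability in the Cauchy problem for Maxwell and elasticity systems, in *Nonlinear Partial Differential Equations and their Applications, Collège de France Seminar XIV*, North-Holland, 2002.

[11] G. Eskin, Global uniqueness in the inverse scattering problem for the Schrödinger operator with external Yang–Mills potentials, *Comm. Math. Phys.* 222 (2001).

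[12] L. Hörmander, *The Analysis of Linear Partial Differential Operators I*, Springer, 1983.

[13] L. Hörmander, On the uniqueness of the Cauchy problem under partial analyticity assumptions, in *Geometrical Optics and Related Topics*, Birkhäuser, 1997.

[14] Y. Kurylev, M. Lassas, Inverse problems and index formulae for Dirac operators, *Adv. Math.* 221 (2009).

[15] Y. Kurylev, M. Lassas, E. Somersalo, Maxwell's equations with a polarization independent wave velocity: direct and inverse problems, *J. Math. Pures Appl.* 86 (2006).

[16] Y. Kurylev, L. Oksanen, G. Paternain, Inverse problems for the connection Laplacian, *J. Differential Geom.* 110 (2018).

[17] M. Lassas, G. Uhlmann, On determining a Riemannian manifold from the Dirichlet-to-Neumann map, *Ann. Sci. École Norm. Sup.* 34 (2001).

[18] C. Laurent, M. Léautaud, Quantitative unique continuation for operators with partially analytic coefficients. Application to approximate control for waves, *J. Eur. Math. Soc.* 21 (2019).

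[19] OpenAI, Smooth anisotropic uniqueness in the Calderón problem from one boundary patch, preprint, github.com/openai/math, 2026.

[20] L. Rachele, An inverse problem in elastodynamics: uniqueness of the wave speeds in the interior, *J. Differential Equations* 162 (2000).

[21] P. Stefanov, G. Uhlmann, A. Vasy, Local recovery of the compressional and shear speeds from the hyperbolic DN map, *Inverse Problems* 34 (2018).

[22] D. Tataru, Unique continuation for solutions to PDE's; between Hörmander's theorem and Holmgren's theorem, *Comm. PDE* 20 (1995).

[23] Y. Yi, Leakage detection, collision relation, and self-adjoint cancellation in multi-velocity systems, arXiv:2606.25218.
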